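\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mcg}{{\mathrm{Mod}}}
\newcommand{\esg}{{\mathscr{E}}}
\newcommand{\stable}{{\mathtt{s}}}
\newcommand{\CPlane}{{\mathbb{C}\mathrm{P}^2}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Extendable subgroups of knotted surfaces]{The extendable subgroups of knotted surfaces of large genus in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large genus, we determine which subgroups of the mapping class group occur as the smooth extendable subgroup of a knotted surface in the $4$-sphere. They are exactly the recursively enumerable subgroups that preserve an even spin structure. The surface can be chosen incompressible, and with the same extendable subgroup in the topological category. In these genera, every recursively enumerable subgroup also occurs as a stable extendable subgroup.
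\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical knot has no interesting reparametrizations, because the mapping class group of the oriented circle is trivial. A knotted surface of positive genus has many, and one would like to know which of them come from symmetries of the ambient space. In this paper we find all the possible answers when the genus is large.

Let $\Sigma$ be the closed oriented surface of genus $g$. A \emph{knotted surface} will be a smooth embedding
$$K:\Sigma\hookrightarrow S^4.$$
It determines three subgroups of the mapping class group,
$$\esg^\infty_K\,\leq\,\esg_K\,\leq\,\esg^\stable_K\,\leq\,\mcg(\Sigma).$$
The \emph{smooth extendable subgroup} $\esg_K^\infty$ consists of the classes that extend via $K$ to orientation-preserving diffeomorphisms of $S^4$. The \emph{extendable subgroup} $\esg_K$ is defined in the same way with homeomorphisms. The \emph{stable extendable subgroup} $\esg^\stable_K$, introduced by Liu, Ni, Sun and Wang \cite{LNSW}, allows homeomorphisms of $S^4\#Y$ for any closed simply connected $4$-manifold $Y$.

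There are two general restrictions on $\esg_K^\infty$. First, $K$ induces a spin structure on $\Sigma$, or equivalently a quadratic form $q_K$ on $H_1(\Sigma;\ZZ/2)$, called the Rokhlin form. This form is \emph{even}, meaning that its Arf invariant is zero, and extendable classes preserve it. Second, $\esg_K^\infty$ is \emph{recursively enumerable}: some algorithm lists the words, in a finite generating set of $\mcg(\Sigma)$, that represent its elements. The second condition holds for every finitely generated subgroup.

Our main result is that there are no other restrictions. \emph{There is a constant $g_0$ such that, for $g\geq g_0$, a subgroup of $\mcg(\Sigma)$ is the smooth extendable subgroup of a knotted surface if and only if it is recursively enumerable and preserves an even form} (Corollary~\ref{classification}). More precisely, let $H\le\mcg(\Sigma)$ be recursively enumerable, and let $q$ be an even form with stabilizer $\mcg(\Sigma,q)$. Theorem~\ref{main} gives a knotted surface with
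$$\esg^\stable_K=H,\qquad \esg_K^\infty=\esg_K=H\cap\mcg(\Sigma,q).$$
This surface is \emph{incompressible}, that is, the boundary of its exterior is $\pi_1$--injective. We do not compute $g_0$, and the method does not reach small genera, including the tori studied in \cite{LNSW}.

The knot group gives the upper bound for $\esg^\stable_K$. The main difficulty is the lower bound, which requires diffeomorphisms of $S^4$ itself. Surgery theory provides them only after an uncontrolled number of trivial handles have been added to $K$. We build the exterior from a group presentation in such a way that some of its relators do the work of trivial handles, although $K$ has none. We then factor each mapping class into steps supported on pieces of bounded genus. These steps have finitely many models, so they need a bounded number of such relators, and the same relators can be reused. Higman's embedding theorem makes the bound independent of $H$.

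Section~\ref{Sec-bg} reviews earlier work. Section~\ref{Sec-diagrams} explains how presentations give knotted surfaces and what trivial handles achieve. Section~\ref{Sec-chains} constructs the $3$-manifolds on which our presentations are based. Section~\ref{Sec-standard} constructs the surfaces and the diffeomorphisms between them. The main theorem is proved in Section~\ref{Sec-main}. Examples and questions follow in Sections~\ref{Sec-misc} and~\ref{Sec-questions}.

\section{Background}\label{Sec-bg}

Here we recall what is known about extendable subgroups, and we name the sources of the methods used later.

\subsection{Extendable subgroups}
For an unknotted surface, $\esg^\infty_K=\mcg(\Sigma,q_K)$. This is due to Montesinos for the torus \cite{Mo} and to Hirose in general \cite{Hi2}. Hirose also computed the group for spun tori \cite{Hi1}. Ding, Liu, Wang and Yao \cite{DLWY} proved that homeomorphisms obey the spin restriction as well:
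\begin{equation}\label{spinbound}
\esg_K\leq\mcg(\Sigma,q_K).
\end{equation}
The extension problem for a single mapping class, with the embedding allowed to vary, is studied in \cite{WW}.

Liu, Ni, Sun and Wang used a seminorm on $H_1$ to find knotted tori with finite extendable subgroup \cite{LNSW}. Q.~Liu adapted the seminorm to all genera, obtaining extendable subgroups with finite image in the symplectic group \cite{Liu}. Niu computed the extendable subgroup after one rim surgery on the unknotted surface \cite{Niu1}, and then constructed surfaces with $\esg_K$ trivial in every genus $g\geq3$ \cite{Niu2}. The latter paper, which places the realization question within \cite[Problem 4.39]{K3}, is the closest to ours. Like \cite{LNSW} and \cite{Niu2}, we obstruct extensions by means of the knot group and its peripheral subgroup. For other ambient $4$-manifolds, Baykur and Sunukjian obtain rigidity from Seiberg--Witten theory and from hyperbolic geometry \cite{BS2}.

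\subsection{Presentations and handles}
Andrews and Curtis \cite{AC} observed that certain moves on a presentation preserve the associated $5$-dimensional handlebody. Our Lemma~\ref{moves} is a relative form of this observation. The link between Wirtinger presentations and $H_2$, used in Lemma~\ref{datum}, is classical; see Simon \cite{Si}.

Adding $1$-handles to knotted surfaces was studied by Hosokawa and Kawauchi \cite{HK}, Boyle \cite{Bo}, and Baykur and Sunukjian \cite{BS1}. Proposition~\ref{stabilization} is an auxiliary statement in that tradition. Its proof starts from Kervaire's method of constructing concordances by surgery \cite{Ke}; compare also \cite{Su}.

\subsection{Embedding theorems for groups}
A group is \emph{acyclic} if it has the integral homology of a point. It is \emph{of type F} if it has a finite classifying space, and it is then finitely presented and torsion-free. We use the following results.

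\begin{theorem}\label{embedding}\
\begin{enumerate}
\item \textup{(\cite{Hig2,BDM})} There is a finitely presented acyclic group that contains every finitely generated, recursively presented group.
\item \textup{(\cite{BDH})} Every group of type F embeds in an acyclic group of type F.
\item \textup{(\cite{Hig1})} There is a finitely presented, perfect, torsion-free group on four generators that contains a free group of rank two.
\end{enumerate}
\end{theorem}

The knot groups of Subsection~\ref{Subsec-groups} are a variant of a construction of Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS}. We use standard facts about amalgams and their Bass--Serre trees \cite{LS,Se}, and about mapping class groups \cite{FM}, without further reference.

\section{Knotted surfaces from presentations}\label{Sec-diagrams}

This section provides two sources of diffeomorphisms between exteriors: moves on presentations, and trivial handles.

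The boundary of the exterior $X_K$ has a canonical product structure $\Sigma\times S^1$, for which $H_1(\Sigma)\to H_1(X_K)$ is zero \cite[Lemma 3.1]{LNSW}. The circle factor is the meridian $\mu$. The map $\pi_1(\Sigma\times S^1)\to\pi_1(X_K)$ is the \emph{peripheral homomorphism}, and its image is the \emph{peripheral subgroup}. The spin structure of $S^4$ restricts to the product of $q_K$ and the bounding structure on $S^1$.

\subsection{Diagrams}
Let $N$ be a compact connected spin $3$-manifold with connected nonempty boundary. A \emph{diagram} over $N$ is a finite set $x$ of letters, together with a finite list of relators in
$$(\pi_1(N)\times\gen{\mu})*\FF(x),$$
where $\FF(x)$ is the free group. We often write relators as equations. The quotient by the relators is the \emph{group} of the diagram.

Attach to $N\times D^2$ a $1$-handle for each letter, along the interior of $N\times S^1$, and extend the spin structure. The choice of extension is immaterial, since it can be changed by twisting the $1$-handles. Represent the relators by disjoint circles in the interior of $(N\times S^1)\#(S^1\times S^3)\#\cdots\#(S^1\times S^3)$. Attach $2$-handles along them, with the framings over which the spin structure extends. The boundary of the resulting $5$-manifold has the form
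$$X\,\cup\,(\partial N\times D^2).$$
We call $X$ the \emph{exterior} of the diagram. It has boundary $\partial N\times S^1$, and $\pi_1(X)$ is the group of the diagram.

Two diagrams are \emph{equivalent} if they are related by the following moves.
\begin{itemize}
\item[(M1)] Replace a relator $r$ by an element that is conjugate to $r^{\pm1}$ modulo the \emph{other} relators.
\item[(M2)] Add or delete a letter $z$ and a relator $z=w$, where $z$ occurs neither in $w$ nor in any other relator.
\end{itemize}

\begin{lemma}\label{moves}\
\begin{enumerate}
\item The exteriors of equivalent diagrams are diffeomorphic relative to the boundary.
\item Suppose that $N\times D^2$ has a handle decomposition with one $0$-handle and no handles of index above two. Add the letters and relators of a diagram to the corresponding presentation of $\pi_1(N)$, putting $\mu=1$. If the result can be reduced to the empty presentation by \textup{(M1)} and \textup{(M2)}, then $X\cup(\partial N\times D^2)$ is diffeomorphic to $S^4$.
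\end{enumerate}
\end{lemma}

\begin{proof}
For (M1), perform the other surgeries first. The two remaining circles are then freely homotopic in the interior of a $4$-manifold, so they are isotopic. Their framings correspond, as both are determined by the spin structure. The move (M2) adds or deletes a cancelling pair of handles. This proves (1). A $5$-dimensional handlebody without handles of index above two has the same fundamental group as its boundary. So the same argument shows that the $5$-manifold in (2) is a ball.
\end{proof}

In the situation of (2), $X$ is the exterior of the knotted surface $\partial N\times\{0\}$. If $H_1(\partial N)\to H_1(X)$ is zero, then the product structure on $\partial X$ is the canonical one, and the Rokhlin form is the form induced on $\partial N$ by $N$.

\subsection{Trivial handles}
Let $\Sigma^{(k)}\subset\Sigma\times[0,1]$ be the Heegaard surface obtained by stabilizing $\Sigma\times\{1/2\}$ $k$ times inside a small ball. Its $j$th new handle carries dual curves $\alpha_j$ and $\beta_j$, which bound disks below and above it, respectively. Extend a knotted surface $K$ to an embedding of $\Sigma\times[0,1]$ along the canonical framing, and let $K^{(k)}$ be the restriction to $\Sigma^{(k)}$. We say that $K^{(k)}$ is obtained by adding $k$ \emph{trivial handles}. It has the same group as $K$.

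For a surface given by a diagram, one adds a trivial handle by taking the boundary connected sum of $N$ with a solid torus and making its core a relator. Indeed, the diagram over a solid torus whose only relator is the core gives the spin of the unknot, which is an unknotted torus.

\begin{proposition}\label{stabilization}
Let $K_0,K_1:\Sigma\hookrightarrow S^4$ have the same Rokhlin form. Suppose that both knot groups are identified with a group $G$ having the integral homology of a circle, so that the two peripheral homomorphisms agree. Then for all large $k$ there is a diffeomorphism between the exteriors of $K_0^{(k)}$ and $K_1^{(k)}$ which is the identity on the boundary, and which induces on $G$ conjugation by a central element of the peripheral subgroup.
\end{proposition}

The proof passes through a concordance.

\begin{lemma}\label{concordance}
After composing $K_1$ with an orientation-preserving diffeomorphism of $S^4$, there is a concordance $\Sigma\times[0,1]\hookrightarrow S^4\times[0,1]$ from $K_0$ to $K_1$ whose exterior $W$ has group $G$, with both ends inducing the given identifications.
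\end{lemma}

\begin{proof}
The closed manifold $X_{K_0}\cup-X_{K_1}$ is spin, has signature zero, and maps to $BG$. The group $\Omega_4^{\mathrm{spin}}(BG)\cong\Omega_4^{\mathrm{spin}}(S^1)\cong\ZZ$ is detected by the signature. So there is a connected spin bordism $W$ over $BG$ between the exteriors, which is a product on the boundary. Surgery on circles makes $\pi_1(W)=G$. Gluing in $\Sigma\times D^2\times[0,1]$ and two $5$-balls gives a closed spin manifold $\hat W$. It is simply connected because $\mu$ normally generates $G$, and hence it is stably parallelizable.

By \cite[\S5]{KM}, $\hat W$ can be turned into a homotopy sphere by successive surgeries on embedded $2$-spheres representing suitable homology classes. The map $H_2(W)\to H_2(\hat W)$ is onto, since $H_2(\hat W,W)$ is generated by a meridian disk and $\mu$ has infinite order in $H_1(W)$. The map $\pi_2(W)\to H_2(W)$ is onto, since $H_2(G)=0$. Thus each sphere can be chosen inside $W$. Such a surgery keeps $W$ spin with group $G$, so the process can be continued. A homotopy $5$-sphere is diffeomorphic to $S^5$, and removing the two balls leaves $S^4\times[0,1]$.
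\end{proof}

\begin{proof}[Proof of Proposition~\ref{stabilization}]
Isotope the concordance so that the height is a Morse function on it, with critical points in order of index; this is possible in codimension two \cite{BP}. Let $S_0$ be a level surface between the indices one and two. A critical point of index $i$ adds an $(i+1)$-handle to the exterior. So $W$ is built from the exterior of $S_0$ by attaching $3$- and $4$-handles on both sides, and the group of $S_0$ is $G$.

The surface $S_0$ is a Heegaard surface of $\Sigma\times[0,1]$. Creating a cancelling pair of critical points of indices one and two stabilizes the splitting, and adds a trivial handle to $S_0$. By the Reidemeister--Singer theorem we may assume that the splitting is standard. Stabilize $e$ more times, where $e$ is any integer exceeding the total number of minima and maxima, and call the new level surface $S$. Reparametrize the concordance relative to its ends so that $S$ is the image of $\Sigma^{(k)}$.

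We will show that $S$ is isotopic to $K_0^{(k)}$ as a parametrized surface, by an isotopy that extends over the lower half $V$ of the concordance. Such an isotopy respects the identifications of the groups with $G$, up to the peripheral conjugation caused by moving the base point. The upper half gives the same conclusion for $K_1^{(k)}$. Uniqueness of tubular neighborhoods and of canonical framings then gives a diffeomorphism of exteriors that is the identity on the boundary. It induces conjugation by a peripheral element, which must centralize the peripheral subgroup.

First we remove the minima. The surface $S_0$ is obtained from $K_0$ by adding the boundaries $O_i$ of disjoint $3$-balls missing $K_0$, and then surgering along disjoint $1$-handles, which may pass through the balls. For each $i$, take one of the $e$ trivial handles and slide its feet along $S_0$, one onto $K_0$ and the other onto $O_i$. The group of $K_0$ maps onto that of $S_0$, so every element of the latter is represented by a loop missing the balls. Hence the core of our handle is homotopic, and therefore isotopic, in the exterior of $S_0$ to an arc missing the balls. Now attach these handles before all the others. Together with the balls they merely push $K_0$ through an isotopy, so they cancel the minima.

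Thus $V$ consists of a collar of $K_0$ and $1$-handles. Turn each handle near its feet into the direction of the collar. Then $V$ is the graph of a Morse function on a $3$-manifold embedded in $S^4$. Changing the function relative to the boundary changes the graph by an isotopy. So we may use the standard handle decomposition of the part of $\Sigma\times[0,1]$ below $\Sigma^{(k)}$. It exhibits $S$ as a parallel copy of $K_0$, surgered along $k$ handles with feet in a small disk. The $j$th handle has belt circle $\alpha_j$, and its core runs parallel to $\beta_j$.

The curve $\beta_j$ bounds a disk in the concordance, so its canonical push-off is trivial in $G$. Hence the $j$th core represents a power of $\mu$, which we remove by rotating one end around $K_0$. The cores are now homotopic, and so isotopic, to the standard ones. The parametrization of $S$ can still differ from $K_0^{(k)}$ by powers of the twists along the $\alpha_j$. Even powers are removed by isotopies of the handles, because $\pi_1(\mathrm{SO}(3))=\ZZ/2$. An odd power would change the value of the Rokhlin form on $\beta_j$. That value is zero for both surfaces, since $\beta_j$ bounds a disk in the spin manifold $\Sigma\times[0,1]$.
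\end{proof}

\section{Chains of blocks}\label{Sec-chains}

We now construct the $3$-manifolds over which our diagrams are taken. Fix an integer $h\geq10$; its value is specified in Subsection~\ref{Subsec-groups}.

\subsection{Blocks and chains}
Let $J$ be the exterior of the figure-eight knot. As the knot is two-bridge, $J$ has a handle decomposition giving a presentation $\gen{\gamma,y\mid y=\omega\gamma\omega^{-1}}$, where $\gamma$ is a meridian and $\omega$ is a word. Let $\lambda$ be the longitude commuting with $\gamma$. Fix $\eta\in\pi_1(J)$ of infinite order with
$$\gen{\gamma,\lambda,\eta}=\gen{\gamma,\lambda}*\gen\eta.$$
Since $J$ is hyperbolic, ping-pong shows that a high power of a parabolic element with a different fixed point from $\gamma$ will do.

Let $F$ be a surface of genus $h$ or $h+1$ with one boundary component, and let $a_j,b_j$ be standard generators of $\pi_1(F)$. A \emph{block} $B$ is obtained by gluing $F\times[0,1]$ to $J$, identifying $\partial F\times[0,1]$ with a meridional annulus. Thus $\gamma=\prod[a_j,b_j]$ in $\pi_1(B)$. The \emph{spare element} of $B$ is
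$$\sigma=a_1\eta^{-1}.$$

Represent $b_1$ and $b_2$ by disjoint annuli in $F\times\{1\}$. A \emph{chain} $N=B_1\cup\cdots\cup B_p$ is an oriented manifold obtained from $p$ blocks by gluing the $b_2$-annulus of each block to the $b_1$-annulus of the next. We arrange that the base paths of two identified generators meet on the boundary of their annulus. These paths form an arc in $\partial N$, along which we identify all base points. Then $\pi_1(N)$ is the amalgam of the groups $\pi_1(B_i)$ along the shared generators.

The boundary of $N$ is connected. If $B_i$ is made from a surface of genus $h_i$, then $\partial N$ has genus
$$g=1+\sum_{i=1}^p(2h_i-1).$$
Since $2h-1$ and $2h+1$ are coprime, every large $g$ occurs, and $p\to\infty$ as $g\to\infty$.

Write $\Pi_N$ for the quotient of $\pi_1(N)$ by the spare elements of all its blocks. A subchain consisting of two adjacent blocks is called a \emph{pair}.

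\begin{lemma}\label{chain}
For every chain $N$, the group $\Pi_N$ is of type F, and $\pi_1(\partial N)\to\Pi_N$ is injective. If $p\geq5$, then $\pi_1(\partial N)$ is its own normalizer in $\Pi_N$, and it is not conjugate into $\pi_1(\partial M)$ for any block or pair $M$.
\end{lemma}

\begin{proof}
Consider a block first, and put $D=\pi_1(F)*_{\gen\gamma}\gen{\gamma,\lambda}$. By Britton's lemma, $\pi_1(\partial B)$ embeds in $D$ as $\pi_1(F)*_{\gen\gamma}\lambda\pi_1(F)\lambda^{-1}$. The elements $\gamma,a_1$ generate a free group of rank two, so $\gen{\gamma,\lambda,a_1}=\gen{\gamma,\lambda}*\gen{a_1}$ in $D$. Hence
$$\Pi_B=D*_{\ZZ^2*\ZZ}\pi_1(J).$$
This group is of type F and contains $\pi_1(\partial B)$.

For a chain, let $\Theta$ be the union of the surfaces $\partial B_i$. Its group is an amalgam of the groups $\pi_1(\partial B_i)$ over infinite cyclic subgroups. As $\Theta$ is the union of $\partial N$ and the gluing annuli, its group is also a multiple HNN extension of $\pi_1(\partial N)$ over infinite cyclic subgroups. Finally, $\Pi_N$ is obtained from $\pi_1(\Theta)$ by amalgamating each $\Pi_{B_i}$ along $\pi_1(\partial B_i)$. The first assertion follows.

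The group $\pi_1(\partial N)$ maps onto $H_1(\Pi_N)$, which has rank $g-p>(2h-2)p$. For $p\geq 5$ this exceeds $8h+6$, an upper bound for the rank of $\pi_1(\partial M)$. So $\pi_1(\partial N)$ is not conjugate into $\pi_1(\partial M)$. It therefore fixes just one vertex in the tree of the above splitting of $\Pi_N$, and its normalizer lies in $\pi_1(\Theta)$. Being noncyclic, it also fixes just one vertex in the tree of the HNN splitting of $\pi_1(\Theta)$. Hence it is its own normalizer.
\end{proof}

From now on $N$ is a chain with $p\geq5$ and with a spin structure. We write
$$\Sigma=\partial N,\qquad\pi=\pi_1(\Sigma),\qquad\Pi=\Pi_N,$$
and let $q$ be the induced form on $\Sigma$, which is even.

\subsection{Local generators}\label{Subsec-local}
For a pair $M$, put $R_M=\Sigma\cap\partial M$. The closure of $N-M$ has one or two components. Choose one with the most blocks and call it the \emph{near side}. The other, if present, is the \emph{far side}. When working with $M$, we take as base point the point where the base arc meets the annulus between $M$ and the near side.

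A diffeomorphism $\tau$ of $R_M$ that is the identity near $\partial R_M$ extends by the identity to both $\Sigma$ and $\partial M$. We call $\tau$ \emph{spin} if it preserves the spin structure of $\partial M$. The \emph{type} of $M$ records the sizes of its blocks, which of its end annuli are glued, its spin structure, and the choice of near side. As $N$ varies, there are only finitely many types.

\begin{lemma}\label{generators}
There are finite sets $\mathcal T_M$ of such diffeomorphisms, depending only on the type of $M$, with the following properties. Their disjoint union $\mathcal T$ generates $\mcg(\Sigma)$, and the subgroup generated by the spin elements of $\mathcal T$ contains $\mcg(\Sigma,q)$.
\end{lemma}

\begin{proof}
Let $\mathcal T_M$ consist of finitely many generators of $\mcg(R_M)$ and finitely many generators of its finite-index subgroup of spin elements.

The surface $\Sigma$ is a row of subsurfaces $\Sigma\cap\partial B_i$ of genus at least $2h-2$, and consecutive ones meet in two circles. So we can choose disjoint one-holed tori $T_1,\dots,T_g$, and disjoint bands joining consecutive tori, such that any six consecutive tori and the bands between them lie in some $R_M$. Let $U_j$ be the union of $T_j$, $T_{j+1}$ and their band. By Lickorish's theorem, the classes supported in the $U_j$ generate $\mcg(\Sigma)$. This proves the first property.

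For an even form $q'$, put
$$\epsilon_j(q')=\sum_{i\leq j}\big(\mathrm{Arf}(q'|_{T_i})-\mathrm{Arf}(q|_{T_i})\big)\in\ZZ/2,$$
so that $\epsilon_g(q')=0$. On $U_j$, and likewise on $T_j$, forms with the same Arf invariant are equivalent. We can therefore carry $q'$ to $q$ in three rounds. First, for each odd $j<g$, apply a class supported in $U_j$ that makes $\epsilon_j$ zero; it does not change the other $\epsilon_i$. Next do the same for each even $j<g$. Finally, match the form with $q$ on each $T_j$ by a class supported there. Choose each factor as a function only of the current form on its support and the current $\epsilon_j$, and take the identity whenever possible. Call the product $f_{q'}$.

By Schreier's lemma, $\mcg(\Sigma,q)$ is generated by the classes $f_{\phi q'}\,\phi\,f_{q'}^{-1}$ with $\phi$ supported in some $U_j$. The forms $q'$ and $\phi q'$ agree on $T_i$ for $i\neq j,j+1$, and have the same $\epsilon_i$ for $i\neq j$. Within a round the factors have disjoint supports. So all factors away from $U_j$ cancel, and the class is supported in the union of the $T_i$ with $j-2\leq i\leq j+3$ and their bands. This subsurface has connected boundary and lies in some $R_M$. The class preserves the form on it, so it is a spin element of $\mcg(R_M)$.
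\end{proof}

We attach two groups to each $\tau\in\mathcal T_M$. Amalgamate two copies of $\Pi_M$ along $\pi_1(\partial M)$ using $\tau_*$, and apply Theorem~\ref{embedding}(2). This gives an acyclic group $A_\tau$ of type F and embeddings
$$j_0,j_1:\Pi_M\to A_\tau,\qquad j_0=j_1\circ\tau_*\ \text{ on }\pi_1(\partial M).$$
We make these choices once for each of the finitely many types of $(M,\tau)$.

Let $\Delta_M$ be the fundamental group of $\partial M\cup\overline{N-M}$, modulo the spare elements of the blocks outside $M$. It contains $\pi$ and $\pi_1(\partial M)$, and $\Pi=\Delta_M*_{\pi_1(\partial M)}\Pi_M$. Extending $\tau$ by the identity gives an automorphism $\tau_*$ of $\Delta_M$. Using $j_0$, form
$$E_\tau=\Delta_M*_{\pi_1(\partial M)}A_\tau.$$
There are two embeddings $\iota_0,\iota_1:\Pi\to E_\tau$, namely $\iota_0=\id*j_0$ and $\iota_1=\tau_*^{-1}*j_1$. They satisfy
\begin{equation}\label{iota}
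\iota_0=\iota_1\circ\tau_*\quad\text{on }\Delta_M.
\end{equation}

\section{Standard diagrams}\label{Sec-standard}

In this section we associate a knotted surface to a homomorphism defined on $\Pi$. We then show that a local change of the homomorphism only reparametrizes the surface. Throughout, ``$p$ large'' refers to an absolute lower bound.

\subsection{Knot groups of bounded size}\label{Subsec-groups}
Let $A$ be a finitely presented acyclic group, and let $C\leq A$ be finitely generated and perfect. Put
$$\Lambda=\gen{A\times A,\,s\mid s(a,1)s^{-1}=(1,a),\ a\in A}.$$
Identify $C$ with its diagonal copy in $A\times A$. It meets both associated subgroups trivially, so $\gen{C,s}=C*\gen s$. We may thus form the HNN extension
$$G(A,C)=\gen{\Lambda,\,\mu\mid \mu s\mu^{-1}=s^2,\ \mu c\mu^{-1}=c,\ c\in C}.$$
A homomorphism of pairs $(A',C')\to(A,C)$ induces a homomorphism $G(A',C')\to G(A,C)$ preserving $\mu$.

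\begin{lemma}\label{knotgroup}
The group $G=G(A,C)$ is finitely presented and normally generated by $\mu$. It has $H_1(G)\cong\ZZ$ and $H_i(G)\cong H_{i-1}(C)$ for $i\geq2$; in particular $H_2(G)=0$. The centralizer of $\mu$ is $C\times\gen\mu$, and it meets $[G,G]$ in $C$.
\end{lemma}

\begin{proof}
Finite presentability is clear. Killing $\mu$ kills $s$. This identifies the two commuting copies of the perfect group $A$, and so kills them. The group $\Lambda$ has the homology of the circle $s$, and the Mayer--Vietoris sequence gives $H_*(G)$.

An element commuting with $\mu$ translates the axis of $\mu$ in the Bass--Serre tree. After multiplication by a power of $\mu$ it fixes the axis, and so lies in $C*\gen s$. There it is fixed by the substitution $s\mapsto s^2$, so it lies in $C$. The last assertion holds because $C$ is perfect.
\end{proof}

A \emph{Wirtinger datum} of size $(n,m)$ for $(G,\mu)$ is a presentation
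$$G=\gen{\mu,x_1,\dots,x_n\mid x_i=u_i\mu u_i^{-1}\ (1\le i\leq n),\ \ [\mu,v_j]=1\ (1\le j\leq m)}$$
in which every word $v_j$ is itself trivial in $G$. A \emph{spanning list} is a list of $n+1$ elements $u\in G$ such that the conjugates $u\mu u^{-1}$ generate $G$. The datum provides the spanning list $1,u_1,\dots,u_n$.

\begin{lemma}\label{datum}
The group $G(A,C)$ has a Wirtinger datum whose size depends only on $A$ and on the number of generators of $C$.
\end{lemma}

\begin{proof}
The group $G(A,1)$ has a finite presentation on $\mu$ and conjugates $x_i=u_i\mu u_i^{-1}$. Adding one relator for each generator of $C$ gives $G(A,C)=\FF/R$, where $\FF$ is free on $x_0=\mu,x_1,\dots,x_n$, and $R$ is normally generated by words $r_1,\dots,r_l$. Since $H_2(G(A,C))=0$, the group $R/[\FF,R]$ is the kernel of $H_1(\FF)\to\ZZ$. So it is generated by the relators $x_i=u_i\mu u_i^{-1}$. Thus $R$ is normally generated by these relators and the $[x_i,r_j]$. Take the words $u_i^{-1}r_ju_i$, with $u_0=1$, as the $v$'s.
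\end{proof}

Now fix $A$ as in Theorem~\ref{embedding}(1). Let $(n,m)$ be the size given by Lemma~\ref{datum} for subgroups with eight generators, and set
$$h=2n+10.$$
For the rest of this section, $C\leq A$ is any perfect subgroup with eight generators, and $G=G(A,C)$ has a fixed datum of size $(n,m)$.

\subsection{The surface of a homomorphism}
A \emph{slot} in a diagram is a relator $\sigma=v$, where $\sigma$ is a designated element of the fundamental group of the $3$-manifold. Over $N$, the designated elements are the $p$ spare elements. We call $v$ the \emph{load}, and we call the slot \emph{empty} if $v$ is the trivial word. Two facts will be used repeatedly.
\begin{itemize}
\item A slot with load $v$ implies $[\mu,v]=1$, because $\sigma$ commutes with $\mu$.
\item By (M1), a word may be loaded or unloaded whenever the other relators imply that it is trivial.
\end{itemize}

A \emph{package} for a Wirtinger datum of $G$ consists of the letters $x_i$, the relators $x_i=u_i\mu u_i^{-1}$, and $m$ slots loaded with the $v_j$. A package implies all the relations of $G$. It therefore also implies that the designated elements of its slots are trivial. In the remaining relators we may write elements of $G$ without specifying words for them.

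Let $\rho:\Pi\to C$ be a homomorphism. For $z\in\pi_1(N)$ write
$$d(z)=z\,\rho(z)^{-1}.$$

\begin{definition}
A \emph{standard diagram} for $\rho$ is a diagram over $N$ consisting of:
\begin{itemize}
\item[(S1)] a package for $G$;
\item[(S2)] an empty slot for each spare element not used in (S1);
\item[(S3)] the relators $d(b_j)=1$ for every block, with shared generators counted once;
\item[(S4)] the relators $d(a_j)=\nu_j$, $j\geq2$, for every block.
\end{itemize}
Here $\nu_2,\dots,\nu_{2n+3}$ are the words $u^{-1}d(\gamma)u$ and then the words $u^{-1}d(y)u$, where $u$ runs through a spanning list chosen for that block. The remaining $\nu_j$ are trivial.
\end{definition}

The next lemma turns commutation relations into equalities.

\begin{lemma}\label{commute}
Let $B$ be a block. Let $i,\rho:\pi_1(B)\to\Gamma$ be homomorphisms, and let $\Gamma'\leq\Gamma$ contain the image of $\rho$. Suppose that $d(z)=i(z)\rho(z)^{-1}$ centralizes $\Gamma'$ for all $z$ in a generating set. Then $d$ is a homomorphism. If moreover $d(b_j)=1$ for all $j$, then $d(\gamma)=d(y)=1$.
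\end{lemma}

\begin{proof}
If $d(z')$ centralizes $\Gamma'$, then $d(zz')=i(z)d(z')\rho(z)^{-1}=d(z)d(z')$ for every $z$, and the first assertion follows. Next, $d(\gamma)=\prod[d(a_j),d(b_j)]=1$, and $y$ is conjugate to $\gamma$.
\end{proof}

\begin{lemma}\label{standard}
The package, the slot of a block $B$, and the relators \textup{(S3)}, \textup{(S4)} of $B$ imply $z=\rho(z)$ for all $z\in\pi_1(B)$. The exterior of a standard diagram is the exterior of a knotted surface $\Sigma\hookrightarrow S^4$ with group $G$ and Rokhlin form $q$. Its peripheral homomorphism restricts to $\rho$ on $\pi$.
\end{lemma}

\begin{proof}
Work modulo the listed relators. Both $a_j$ and $\rho(a_j)$ commute with $\mu$, and hence so does $\nu_j$. Thus $d(\gamma)$ and $d(y)$ commute with every $u\mu u^{-1}$, so they centralize the image of $G$. It follows that each $d(a_j)$ with $j\geq2$ equals $d(\gamma)$, $d(y)$ or $1$. Also $d(b_j)=d(\sigma)=1$. Since $a_1=\sigma\eta$ and $\eta\in\gen{\gamma,y}$, we have accounted for a generating set of $\pi_1(B)$. By Lemma~\ref{commute}, $d$ is a homomorphism that kills all these generators.

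Hence the natural map from $G$ to the group of the diagram is onto. It has a left inverse defined by $\rho$, so it is an isomorphism.

The manifold $N\times D^2$ has a handle decomposition with generators $a_j,b_j,\gamma,y$ and relators $\gamma=\prod[a_j,b_j]$, $y=\omega\gamma\omega^{-1}$ for each block, where shared generators are identified. Add the diagram and put $\mu=1$. We can then cancel, in this order, the $x_i$, the $b_j$, the elements $\gamma$, the elements $y$, the $a_j$ with $j\geq2$, and finally each $a_1$ against its slot. So Lemma~\ref{moves}(2) applies. The product structure on the boundary is canonical because $C\leq[G,G]$, and so the Rokhlin form is $q$.
\end{proof}

\begin{proposition}\label{independence}
For $p$ large, the exterior $X(\rho)$ of a standard diagram depends, up to diffeomorphism relative to the boundary, only on the $C$--conjugacy class of $\rho$.
\end{proposition}

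We prove this by means of two operations, which are used again in the next subsection. The first is \emph{adjoining} a group. Let $(G',\mu)$ have a Wirtinger datum of size $(n',m')$, with letters $x_i'$ and words $u_i',v_j'$. Let $\theta:G'\to G$ be a homomorphism preserving $\mu$, and put $\delta_i=x_i'\,\theta(x_i')^{-1}$. The \emph{links} for $\theta$ are the words $u^{-1}\delta_iu$, with $u$ in the spanning list of the datum of $G$.

\begin{lemma}\label{adjoin}
Suppose that a diagram contains a package for $G$ and $n'(n+1)+m'$ empty slots. Then it is equivalent to the diagram obtained by adding a package for $G'$ and loading the links, using these slots. The two packages and the links imply $x_i'=\theta(x_i')$.
\end{lemma}

\begin{proof}
Add the letters $x'_i$ with the relators $\delta_i=1$, and load the links. Modulo the package for $G$ and the links alone, every $\delta_i$ centralizes the image of $G$. So conjugation by $x_i'$ acts on that image as conjugation by $\theta(x_i')$ does. Consequently
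$$u_i'\,\mu\,u_i'^{-1}=\theta(u_i')\,\mu\,\theta(u_i')^{-1}=\theta(x_i').$$
By (M1) we may replace each relator $\delta_i=1$ by $x_i'=u_i'\mu u_i'^{-1}$, and the new relators still imply $\delta_i=1$. They therefore imply $v'_j=\theta(v'_j)=1$, so we may load the $v_j'$.
\end{proof}

The second operation is \emph{clearing} a block or pair $M$. Take a standard diagram with $G'$ adjoined along $\theta$, and suppose that $\rho=\theta\circ j$ on $\Pi_M$ for some homomorphism $j:\Pi_M\to G'$. We also allow the case in which nothing is adjoined, with $G'=G$ and $j=\rho$. For $z\in\pi_1(M)$, the move (M1) lets us rewrite $d(z)$ as $z\,j(z)^{-1}$. The \emph{clearing words} are the words $u^{-1}d(z)u$. Here $z$ runs through the generators $a_j,b_j,y$ of the blocks of $M$, and $u$ runs through the spanning list of the datum of $G'$.

\begin{lemma}\label{clear}
Suppose that the slots of $M$ are empty. Then one obtains an equivalent diagram by loading the clearing words into empty slots outside $M$, and replacing the relators \textup{(S4)} of $M$ by $d(a_j)=1$, $j\geq2$.
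\end{lemma}

\begin{proof}
The clearing words can be loaded, by Lemma~\ref{standard}. They then imply that $d(z)$ centralizes the image of $G'$ for each generator $z$. By Lemma~\ref{commute}, these loads, the package for $G'$ and (S3) imply $d(\gamma)=d(y)=1$ in each block of $M$. Hence $\nu_j=1$ follows without using (S4), and (M1) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{independence}]
A load of the package can be moved to an empty slot, by loading a second copy and unloading the first. So the choice of slots does not matter. To change the spanning list of a block, empty its slot and clear the block with $G'=G$. The result no longer involves the list chosen for that block.

Let $\rho'=c\rho c^{-1}$ with $c\in C$. Adjoin a second copy of $G$ along $\theta(z)=c^{-1}zc$. This fixes $\mu$, and $\theta\circ\rho'=\rho$. Rewrite (S3) and (S4) in the new letters. They become the corresponding relators for $\rho'$, with conjugated spanning lists. Load the links for $\theta^{-1}$. Together with the two packages they imply $\delta_i=1$, so we may unload the links for $\theta$. Now Lemma~\ref{adjoin}, read backwards, removes the original package and leaves a standard diagram for $\rho'$. The number of slots used is bounded in terms of $n$ and $m$.
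\end{proof}

\subsection{The local move}
The following proposition is the geometric core of the paper. Its bound on $p$ does not depend on $C$ or on $\kappa$.

\begin{proposition}\label{localmove}
For $p$ large the following holds. Let $\tau\in\mathcal T_M$ be spin, and let $\kappa:E_\tau\to C$ be a homomorphism. Then there is a diffeomorphism
$$X(\kappa\circ\iota_0)\longrightarrow X(\kappa\circ\iota_1)$$
that restricts to $\tau\times\id$ on $\Sigma\times S^1$.
\end{proposition}

We first treat a model that depends only on the type of $(M,\tau)$. Put $G'=G(A_\tau,A_\tau)$ and fix a Wirtinger datum for it. By Lemma~\ref{knotgroup}, $G'$ has the homology of a circle.

Let $L$ be the boundary connected sum of $M$ with a handlebody of genus $l$, taken in the annulus facing the near side. Extend the spin structure of $M$ over $L$, and extend $\tau$ by the identity to $\partial L$. Designate free generators $s_1,\dots,s_l$ of the handlebody group for use in slots. For $\varepsilon=0,1$ put $d_\varepsilon(z)=z\,j_\varepsilon(z)^{-1}$. Let $\mathcal L_\varepsilon$ be the diagram over $L$ consisting of:
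\begin{itemize}
\item a package for $G'$ and the clearing words for $d_\varepsilon$, using slots $s_i$;
\item empty slots for the remaining $s_i$ and for the two spare elements of $M$;
\item for both blocks of $M$, the relators $d_\varepsilon(b_j)=1$ for all $j$ and $d_\varepsilon(a_j)=1$ for $j\geq2$, with the shared generator counted once.
\end{itemize}
Let $Y_\varepsilon$ be its exterior.

\begin{lemma}\label{model}
The group of $\mathcal L_\varepsilon$ is $G'$. For some $l$ depending only on the type of $(M,\tau)$, there is a diffeomorphism $f:Y_0\to Y_1$ that equals $\tau\times\id$ on $\partial L\times S^1$ and induces the identity on $G'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{commute}, the relators imply that $d_\varepsilon$ is trivial on $\pi_1(M)$. Hence they imply that every $s_i$ is trivial. As in Lemma~\ref{standard}, the group is $G'$. The cancellations in the proof of that lemma, followed by cancellation of the $s_i$, show that $Y_\varepsilon$ is the exterior of a knotted surface $K_\varepsilon:\partial L\hookrightarrow S^4$.

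The surfaces $K_0$ and $K_1\circ\tau$ have the same peripheral homomorphism, because $j_0=j_1\circ\tau_*$. They have the same Rokhlin form, because $\tau$ is spin. Increasing $l$ adds trivial handles to both. So Proposition~\ref{stabilization} gives $f$ for some $l$, except that $f_*$ may be conjugation by a central element of the peripheral subgroup $j_0(\pi_1(\partial M))\times\gen\mu$. Such an element is a power of $\mu$. We correct it by rotating the circle factor across a collar of the boundary.

The extensions of the spin structure over $L$ differ by twists along meridian disks of the handlebody. These twists act trivially on $\pi_1(L)$ and commute with $\tau$ on $\partial L$. So the same $l$ works for all of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{localmove}]
Put $\rho_\varepsilon=\kappa\circ\iota_\varepsilon$. The restriction of $\kappa$ to $A_\tau$ induces $\theta:G'\to G$, and $\rho_\varepsilon=\theta\circ j_\varepsilon$ on $\Pi_M$.

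Choose $l$ spare elements on the near side, and represent them by an embedded wedge of circles there. Adding a thin neighborhood of the wedge to $M$ embeds $L$ in $N$, with the $s_i$ going to these spare elements. Take a standard diagram for $\rho_\varepsilon$, adjoin $G'$ along $\theta$, and clear $M$. Use the slots $s_i$ for the package of $G'$ and for the clearing words. Use other slots on the near side for the package of $G$ and for the links. Make the same choices for $\varepsilon=0,1$. There are finitely many types, and the near side has at least $(p-2)/2$ slots, so all this is possible once $p$ exceeds an absolute bound.

The resulting diagram has exterior $X(\rho_\varepsilon)$, and it contains $\mathcal L_\varepsilon$. Attach the handles belonging to $\mathcal L_\varepsilon$ inside $L\times S^1$. Then $X(\rho_\varepsilon)$ is obtained from
$$Z_\varepsilon=Y_\varepsilon\,\cup\,\Big(\big(\overline{N-L}\times S^1\big)\,\#\,n(S^1\times S^3)\Big)$$
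by surgery along the remaining relators. Extend $f$ by the identity to a diffeomorphism $Z_0\to Z_1$. It equals $\tau\times\id$ on $\Sigma\times S^1$. The group $H_1(Y_\varepsilon)$ is generated by $\mu$, and each component of the second piece meets $Y_\varepsilon$ in a connected set. So $H_1(Z_\varepsilon)$ is carried by the second piece, and hence $f$ preserves the spin structures. Therefore $f$ takes $X(\rho_0)$ to the result of spin surgery on $Z_1$ along the images of the remaining relators. It remains to identify these images.

The map $f_*$ fixes $\mu$, the letters of both packages, and the groups of the blocks on the near side. By (\ref{iota}), $\rho_0=\rho_1$ on those groups. So $f_*$ takes the package for $G$, the links and the remaining relators of the near side to their counterparts for $\rho_1$.

The base path to the far side crosses $R_M$. So there is $c\in\pi_1(\partial M)$ such that $f_*(z)=\tau_*(z)=czc^{-1}$ for every $z$ in the group of the far side. Put $\bar c=\rho_1(c)\in C$. By (\ref{iota}), $\rho_0(z)=\bar c\,\rho_1(z)\,\bar c^{-1}$. The diagram $\mathcal L_1$, the package for $G$ and the links imply $c=\bar c$. Modulo these relators,
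$$f_*\big(z\,\rho_0(z)^{-1}\big)=\bar c\,\big(z\,\rho_1(z)^{-1}\big)\,\bar c^{-1}.$$
Thus the image of each remaining relator of the far side is conjugate to its counterpart for $\rho_1$, with every $u$ in the spanning list replaced by $\bar c^{-1}u\bar c$. This is again a spanning list, since $\bar c$ commutes with $\mu$. After moves (M1), we have a standard diagram for $\rho_1$ with $G'$ adjoined and $M$ cleared. By Lemmas~\ref{adjoin} and~\ref{clear} and Proposition~\ref{independence}, its exterior is $X(\rho_1)$.
\end{proof}

\section{Realization of subgroups}\label{Sec-main}

We can now state and prove the main theorem.

\begin{theorem}\label{main}
There is an integer $g_0$ with the following property. Let $\Sigma$ have genus $g\geq g_0$, let $q$ be an even quadratic form on $H_1(\Sigma;\ZZ/2)$, and let $H\leq\mcg(\Sigma)$ be recursively enumerable. Then there is an incompressible smooth knotted surface $K:\Sigma\hookrightarrow S^4$ with $q_K=q$ and
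$$\esg^\stable_K=H,\qquad\esg_K^\infty=\esg_K=H\cap\mcg(\Sigma,q).$$
\end{theorem}

\begin{corollary}\label{classification}
Let $g\geq g_0$. A subgroup of $\mcg(\Sigma)$ equals $\esg_K^\infty$ for some smooth knotted surface $K$ if and only if it is recursively enumerable and preserves an even form. A finitely generated subgroup equals $\esg_K$ for some smooth $K$ if and only if it preserves an even form.
\end{corollary}

Choose $g_0$ so that every surface of genus $g\geq g_0$ bounds a chain $N$ that is long enough for Sections~\ref{Sec-chains} and~\ref{Sec-standard}. Give $N$ a spin structure. All even forms are equivalent, so we may identify $\Sigma$ with $\partial N$ in such a way that the induced form is $q$. The remaining task is to choose the group $C$.

\subsection{A group that records \texorpdfstring{$H$}{H}}
Let $\Omega$ be generated by $\Pi$, the groups $E_\tau$ and letters $t_\tau$, for $\tau\in\mathcal T$, subject to
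$$z=\iota_0(z),\qquad t_\tau^{-1}z\,t_\tau=\iota_1(z)\qquad(z\in\Pi),$$
where $\iota_0,\iota_1$ are the embeddings into $E_\tau$. This is the fundamental group of a graph of groups in which the vertex $\Pi$ is joined to each vertex $E_\tau$ by two edges with group $\Pi$. It is finitely presented and torsion-free. Define
$$\chi:\Omega\to\mcg(\Sigma)$$
by killing the vertex groups and sending $t_\tau$ to $\tau$. Note that $t_\tau zt_\tau^{-1}=\tau_*(z)$ for $z\in\pi$.

\begin{lemma}\label{normalizer}
If $w\in\Omega$ normalizes $\pi$, then it induces the outer automorphism $\chi(w)$ of $\pi$.
\end{lemma}

\begin{proof}
We first claim that if $e\in E_\tau$ and $e^{-1}\pi e\leq\iota_\varepsilon(\Pi)$, then $e\in\iota_\varepsilon(\Pi)$. By Lemma~\ref{chain}, $\pi$ fixes only the vertex $\Delta_M$ in the tree of the amalgam $E_\tau$. The subgroup $\iota_\varepsilon(\Pi)=\Delta_M*_{\pi_1(\partial M)}j_\varepsilon(\Pi_M)$ preserves a subtree through that vertex, and is transitive on the vertices of the same kind in this subtree. The elliptic subgroup $e^{-1}\pi e$ must fix a vertex of the subtree. Its only fixed vertex is $e^{-1}\Delta_M$, and the claim follows.

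Now let $v$ be the vertex with stabilizer $\Pi$ in the tree of $\Omega$. Its neighbors are the vertices $E_\tau$ and $t_\tau E_\tau$. By the claim, the only neighbors of $E_\tau$ fixed by $\pi$ are $v$ and $t_\tau^{-1}v$. So the vertices at distance two from $v$ that are fixed by $\pi$ are the $t_\tau^{\pm1}v$. Since the $t_\tau$ normalize $\pi$, induction on the distance shows that every translate of $v$ fixed by $\pi$ is $tv$ for a word $t$ in the $t_\tau^{\pm1}$. In particular $w=tz$ for such a word $t$ and some $z\in\Pi$ normalizing $\pi$. By Lemma~\ref{chain}, $z\in\pi$.
\end{proof}

Put $\Omega_H=\chi^{-1}(H)$. The words representing its elements can be enumerated, and so can the relations among them. Thus $\Omega_H$ has a recursive presentation on countably many generators.

\begin{proposition}\label{rigid}
The group $\Omega_H$ embeds in a perfect, recursively presented group $C$ with eight generators, such that the following holds. If an automorphism of $C$ preserves $\pi$ and induces $\phi\in\mcg(\Sigma)$ on it, then $\phi\in H$.
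\end{proposition}

\begin{proof}
We first mark $\pi$ with torsion elements. Let $c_1,\dots,c_r\in\pi$ represent the Lickorish curves. A mapping class preserving the conjugacy class of each $\gen{c_i}$ commutes with the twists along these curves. It is therefore central, and hence trivial, as $g\geq3$. Choose distinct odd primes $\ell_1,\dots,\ell_r$, and put
$$Q=\gen{z_0\mid z_0^2}\times\gen{\pi,z_1,\dots,z_r\mid z_i^{\ell_i},\ [z_i,c_i]},\qquad\Omega'=\Omega_H*_\pi Q.$$
The second factor of $Q$ is obtained from $\pi$ by amalgamating each $\gen{c_i}\times\gen{z_i}$ along $\gen{c_i}$. All the edge groups here are torsion-free, and so is $\Omega_H$. The actions on the Bass--Serre trees give the following facts.
\begin{enumerate}
\item Every involution of $\Omega'$ is conjugate to $z_0$, and the centralizer of $z_0$ is $Q$.
\item Every subgroup of order $\ell_i$ in $Q$ is conjugate in $Q$ to $\gen{z_i}$, and the centralizer of $z_i$ in $Q$ is $\gen{z_0,z_i,c_i}$.
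\item The torsion elements of $Q$ generate the kernel of the retraction $Q\to\pi$ that kills $z_0,\dots,z_r$.
\end{enumerate}

Let $P$ and $P'$ be copies of the group in Theorem~\ref{embedding}(3). Choose computable sequences $e_i\in P$ and $e_i'\in P'$ that freely generate free subgroups. Let $w_1,w_2,\dots$ be the generators of a recursive presentation of $\Omega'$, and put
$$C=\gen{\Omega'*P,\ P'\mid w_ie_i=e_i',\ i\geq1}.$$
The subgroup generated by the $w_ie_i$ is free on them, and it injects under the retraction $\Omega'*P\to P$. So $C$ is an amalgam, and its edge group meets the conjugates of $\Omega'$ in $\Omega'*P$ trivially. It follows that $\Omega'$ is malnormal in $C$. Every torsion element of $C$ is conjugate into $\Omega'$, so (1) also holds in $C$. The group $C$ is recursively presented. It is generated by $P$ and $P'$, so it is perfect and has eight generators.

Let $\alpha$ be an automorphism of $C$ that preserves $\pi$ and induces $\phi$. By (1), there is $\xi\in C$ such that $\beta=\xi\alpha(\cdot)\xi^{-1}$ fixes $z_0$, and then $\beta(Q)=Q$. By (3), $\beta$ induces an automorphism $\bar\beta$ of the quotient $\pi$ of $Q$. By (2), $\bar\beta$ preserves the conjugacy class of each $\gen{c_i}$.

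Since $\xi\pi\xi^{-1}=\beta(\pi)\leq Q$, malnormality gives $\xi\in\Omega'$. Write $\xi=\xi_0\xi_1\cdots\xi_k$, where $\xi_0\in Q$ and the later factors lie alternately in $\Omega_H-\pi$ and $Q-\pi$. In the tree of $\Omega'$, the group $\xi\pi\xi^{-1}$ fixes the vertex $Q$ and the edge $\xi\pi$. So it fixes each edge $\xi_0\cdots\xi_i\pi$. No proper subgroup of $\pi$ is isomorphic to $\pi$, so all these edges have the same stabilizer. Hence $\xi_1,\dots,\xi_k$ normalize $\pi$. Those in $\Omega_H$ induce elements of $H$, by Lemma~\ref{normalizer}. Those in $Q$ induce inner automorphisms, since $Q$ retracts onto $\pi$. Thus the outer class of $\bar\beta$ is $\psi\phi$ for some $\psi\in H$. This mapping class is trivial by the choice of the $c_i$, so $\phi\in H$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Embed the group $C$ of Proposition~\ref{rigid} in $A$, and put $G=G(A,C)$. For a word $w$ in the $t_\tau^{\pm1}$, define
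$$\rho^w:\Pi\to\ker\chi\leq C,\qquad\rho^w(z)=w^{-1}zw.$$
Let $\rho:\Pi\to C$ be the inclusion, and let $K$ be the knotted surface with exterior $X=X(\rho)$. By Lemma~\ref{standard} it has Rokhlin form $q$, and $\pi\times\gen\mu$ injects into its group $G$.

\medskip\noindent\emph{The inclusion $\esg_K^\stable\leq H$.} Suppose that $\phi$ extends to an orientation-preserving homeomorphism of $S^4\#Y$, with $Y$ simply connected. By uniqueness of normal bundles \cite[\S9.3]{FQ}, we may assume that the homeomorphism restricts to a bundle map on a tubular neighborhood of $K$. It then induces an automorphism of $G$ that fixes $\mu$, preserves $\pi\times\gen\mu$, and induces $\phi$ on the quotient of this subgroup by $\gen\mu$. By Lemma~\ref{knotgroup} it preserves $C$, and hence also $\pi=C\cap(\pi\times\gen\mu)$. Proposition~\ref{rigid} gives $\phi\in H$.

\medskip\noindent\emph{The inclusion $H\cap\mcg(\Sigma,q)\leq\esg_K^\infty$.} For any $w$ and $\tau$, the formula $\kappa(e)=w^{-1}ew$ defines a homomorphism $\kappa:E_\tau\to\ker\chi\leq C$, with
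\begin{equation}\label{step}
\kappa\circ\iota_0=\rho^w,\qquad\kappa\circ\iota_1=\rho^{t_\tau w}.
\end{equation}
If $\tau$ is spin, Proposition~\ref{localmove} gives a diffeomorphism $X(\rho^w)\to X(\rho^{t_\tau w})$ that restricts to $\tau\times\id$.

Let $\phi\in H\cap\mcg(\Sigma,q)$. By Lemma~\ref{generators}, $\phi=\chi(w)$ for a word $w$ involving only spin elements. Composing the above diffeomorphisms and their inverses gives a diffeomorphism $X(\rho)\to X(\rho^w)$ that restricts to $\phi\times\id$. Since $\phi\in H$, we have $w\in\Omega_H\leq C$. By Proposition~\ref{independence}, $X(\rho^w)$ is diffeomorphic to $X(\rho)$ relative to the boundary. So $\phi\times\id$ extends to a diffeomorphism of $X$, and $\phi$ extends smoothly over $S^4=X\cup(\Sigma\times D^2)$.

Together with (\ref{spinbound}), these two inclusions give $\esg_K^\infty=\esg_K=H\cap\mcg(\Sigma,q)$.

\medskip\noindent\emph{The inclusion $H\leq\esg_K^\stable$.} Let $\phi=\chi(w)\in H$, where $w$ is now any word in the $t_\tau^{\pm1}$. The homomorphisms $\rho$ and $\rho^w$ define a map $N\cup_\phi-N\to BC$. Its class in $H_3(C)=\Omega_3^{\mathrm{SO}}(BC)$ is the signed sum of the classes defined in the same way by the steps (\ref{step}). In one step, the two copies of $\overline{N-M}$ cancel by (\ref{iota}). What remains is a map from $M\cup_\tau-M$ that factors through $BA_\tau$. As $A_\tau$ is acyclic, the class is zero.

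Map $X\cup_{\phi\times\id}-X$ to $BG$, using the identity of $G$ on the first half and $z\mapsto w^{-1}zw$ on the second. The handles of the diagram give a bordism over $BG$ from this manifold to $(N\cup_\phi-N)\times S^1$, which is mapped to $BC\times B\gen\mu$ by a product map. So it is null-bordant. We now apply \cite[Theorem 2]{Kr}: a boundary diffeomorphism between compact $4$-manifolds that is compatible with normal $1$-smoothings extends, after adding copies of $S^2\times S^2$, if the glued manifold is null-bordant over the normal $1$-type. The normal $1$-type of $X\#\CPlane$ is $BG\times B\mathrm{SO}$. Hence $\phi\times\id$ extends over $X\#\CPlane\#k(S^2\times S^2)$ for some $k$, and $\phi\in\esg_K^\stable$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classification}]
The form $q_K$ is even, because $K$ bounds a Seifert hypersurface, which is spin. In view of (\ref{spinbound}) and Theorem~\ref{main}, it remains to show that $\esg^\infty_K$ is always recursively enumerable.

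Homotopic diffeomorphisms of $\Sigma\times S^1$ are isotopic \cite{Wa}. So $\phi\in\esg_K^\infty$ if and only if some diffeomorphism of $X_K$ induces the outer automorphism $\phi_*\times\id$ of $\pi_1(\partial X_K)$. Fix a smooth triangulation of $X_K$. Diffeomorphisms can be approximated by PL homeomorphisms, and in dimension four the converse also holds \cite{Mu,Ce}. So we may use PL homeomorphisms in this criterion. Each of them is a simplicial isomorphism between two subdivisions. After a small perturbation, the vertices of these subdivisions have rational barycentric coordinates. Such isomorphisms can be enumerated, and their actions on $\pi_1(\partial X_K)$ can be computed. Comparing these actions with those of all words in the generators of $\mcg(\Sigma)$ enumerates $\esg_K^\infty$.
\end{proof}

\section{Miscellaneous examples}\label{Sec-misc}

We record some special cases of Theorem~\ref{main}. In all of them the genus is at least $g_0$.

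\subsection{Incompressible surfaces with many symmetries}
Take $H=\mcg(\Sigma)$. Then $K$ has the same extendable subgroup as an unknotted surface, and every mapping class is stably extendable. Yet no essential curve on $K$ bounds a singular disk in the exterior. In particular, $K$ is not the connected sum of an unknotted surface and a knotted sphere. Questions 7.2, 7.3 and 7.4 of \cite{LNSW} are posed for tori. Their analogues in genus at least $g_0$ therefore all have negative answers.

\subsection{Prescribed groups}
The Torelli group is an extendable subgroup. So is the cyclic group generated by any pseudo-Anosov class that fixes an even form, and so is every finite-index subgroup of $\mcg(\Sigma,q)$.

Every finite group is isomorphic to an extendable subgroup. Indeed, it is the deck group of a cover of handlebodies of arbitrarily large genus, and a spin structure lifted from the base gives an invariant even form on the boundary.

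If $H\leq\mcg(\Sigma,q)$, then all three subgroups of Theorem~\ref{main} equal $H$. So the same surface, placed in a ball, realizes $H$ both smoothly and topologically in every closed simply connected smooth $4$-manifold.

\subsection{Undecidable extension problems}
Squares of Dehn twists in two disjoint one-holed tori generate a product of two free groups of rank two inside $\mcg(\Sigma,q)$. This product contains Mihailova's finitely generated subgroup with unsolvable membership problem \cite[Chapter IV.4]{LS}. Hence there is a single knotted surface for which no algorithm decides whether a given mapping class extends, in either category. Taking instead the commutator subgroup of one free factor gives an extendable subgroup that is not finitely generated.

\section{Further questions}\label{Sec-questions}

Each spare element in our construction uses up part of the genus, and we need enough of them to carry the relations of a universal group. For this reason the argument says nothing about small genera. It also produces very large knot groups.

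\begin{question}
What is the least possible value of $g_0$? In particular, is there an incompressible knotted torus in $S^4$ over which an Anosov class extends?
\end{question}

\begin{question}
Is $\esg_K$ recursively enumerable for every locally flat surface $K$? Is there a smooth $K$ in $S^4$ with $\esg_K^\infty\neq\esg_K$?
\end{question}

\begin{question}
Which subgroups occur if the knot group is required to be residually finite, or the exterior to be aspherical?
\end{question}

\end{document}
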